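# Optimal parametrizations of connected self-similar sets, and a characterization of Hölder curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rao and Zhang constructed optimal parametrizations for the invariant sets of *linear* graph-directed systems. We show that, for strongly connected systems with the open set condition, linearity can be replaced by the necessary condition of connectedness. In particular, every nondegenerate connected self-similar set with the open set condition has an optimal parametrization. The same construction solves the endpoint problem of Badger and Vellis for arbitrary iterated function systems. It also gives a metric characterization of the $(1/s)$-Hölder curves in $\mathbb R^N$.

## 1. Introduction

A *continuum* is a nonempty compact connected metric space. It is *nondegenerate* if it has more than one point. A map $\gamma:[0,1]\to X$ is *$(1/s)$-Hölder with constant $H$* if $d(\gamma(t),\gamma(t'))\le H|t-t'|^{1/s}$ for all $t,t'$. Its image is a *$(1/s)$-Hölder curve*. We write $\mathcal L$ for Lebesgue measure on $[0,1]$.

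Let $0<\mathcal H^s(K)<\infty$ and $\mu=\mathcal H^s|_K/\mathcal H^s(K)$. Following [RZ1], a surjection $\gamma:[0,1]\to K$ is an *optimal parametrization* if:

1. $\gamma$ restricts to a bijection between sets of full measure;
2. $\mu(\gamma(F))=\mathcal L(F)$ and $\mathcal L(\gamma^{-1}(B))=\mu(B)$ for all Borel sets $F\subset[0,1]$ and $B\subset K$;
3. $\gamma$ is $(1/s)$-Hölder.

### Previous results

**Optimal parametrizations.** Rao and Zhang [RZ1, Theorem 1.1] constructed them for the invariant sets of a linear graph-directed iterated function system (GIFS), assuming the open set condition (OSC) and positive finite Hausdorff measures. They asked whether every connected self-similar set has one.

Dai, Rao and Zhang [DRZ] proved this for self-similar sets with the OSC that possess a finite *skeleton*. Connected self-similar sets of finite type have skeletons, but there are connected self-similar sets, even reptiles, without one [RZ3].

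**Hölder continuity alone.** Remes [Re] proved that a connected self-similar set with the OSC is a $(1/s)$-Hölder curve, where $s$ is the similarity dimension. Badger and Vellis [BV] extended this to self-similar sets with $\mathcal H^s>0$ in complete metric spaces. These results do not assert properties 1 and 2.

For connected attractors of arbitrary contractions, [BV, Theorem 1.2] gives every exponent below $1/s$ and leaves the endpoint as an open problem.

**General continua.** Ważewski's theorem says that a continuum is a Lipschitz curve if and only if it has finite $\mathcal H^1$ measure. Badger, Naples and Vellis [BNV] showed that for $s>1$ even an Ahlfors $s$-regular curve need not be a $(1/s)$-Hölder curve. They gave a sufficient condition involving flatness and asked for a characterization of the Hölder curves in $\mathbb R^N$. Another sufficient condition is in [BMNS].

To my knowledge, these three questions have remained open.

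### New results

**Theorem A.** *Let $E_1,\dots,E_m$ be the invariant sets of a strongly connected GIFS of contracting similitudes of $\mathbb R^N$ that satisfies the OSC and has similarity dimension $s>0$. Then all the $E_j$ admit optimal parametrizations if and only if all the $E_j$ are connected.*

*In particular, every nondegenerate connected self-similar set with the OSC admits an optimal parametrization.*

No order structure, skeleton or finite type condition is assumed. Strong connectivity cannot be omitted (Example 4.1). Unlike the curves in [RZ1, DRZ], ours are not claimed to come from a finite substitution rule.

**Theorem B.** *Let $\varphi_1,\dots,\varphi_m$ be maps of a complete metric space into itself, with $\operatorname{Lip}\varphi_i\le L_i\in(0,1)$ and $\sum L_i^s=1$. Suppose that the attractor $K$ is connected and nondegenerate, and let $\mu$ be the invariant measure with weights $L_i^s$. Then there is a $(1/s)$-Hölder surjection $\gamma:[0,1]\to K$ with $\gamma_*\mathcal L=\mu$.*

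*If the $\varphi_i$ are injective and $\mu(\varphi_iK\cap\varphi_jK)=0$ for $i\ne j$, then $\gamma$ can be chosen injective on a set of full measure.*

Constant maps can be discarded from such a system [BV, §2.1], so this solves the endpoint problem of [BV].

For a continuum $X$, let $C(x,r)$ be the connected component containing $x$ of the closed ball $B(x,r)\subset X$. Define
$$\Pi_s(X)=\sup\Big\{\sum_i r_i^s:\ \text{the sets }C(x_i,r_i)\text{ are pairwise disjoint},\ 0<r_i\le\operatorname{diam}X\Big\}.$$
A metric space is *doubling* if every ball is covered by a bounded number of balls of half the radius. Every subset of $\mathbb R^N$ is doubling.

**Theorem C.** *Let $X$ be a nondegenerate doubling continuum and $s\ge1$. The following are equivalent.*

* (a) *$X$ is a $(1/s)$-Hölder curve.*
* (b) *There are a Borel probability measure $\mu$ on $X$ and $c>0$ such that $\mu(C(x,r))\ge cr^s$ for all $x\in X$ and $0<r\le\operatorname{diam}X$.*
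* (c) *$\Pi_s(X)<\infty$.*

*The least Hölder constant of a parametrization lies between $\Pi_s(X)^{1/s}$ and $C\,\Pi_s(X)^{1/s}$, where $C$ depends only on $s$ and the doubling constant. The measures in* (b) *are exactly the images of $\mathcal L$ under $(1/s)$-Hölder surjections onto $X$.*

I do not know whether the doubling hypothesis is needed.

All three theorems follow from one theorem about dendrites. Touring a tree is the classical approach, used in [Re, BV]. Using a measure as the time parameter is the "measure-recording" idea of [RZ1]. The new ingredient is a tour that runs along each arc of a decomposition up to six times and shares the side branches among these passes. The sharing uses a colouring lemma from discrete geometry [As].

## 2. Touring a measured dendrite

A *dendrite* is a locally connected continuum containing no simple closed curve. We use the following standard facts [Na, Chapter X].

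* Distinct points $a,b$ are joined by a unique arc $[a,b]$, and it lies in every connected set containing $a$ and $b$.
* Subcontinua are dendrites.
* The complement of a subcontinuum has countably many components. Each is open and has exactly one boundary point.
* An inverse limit of dendrites with monotone bonding maps is a dendrite.

For $a\neq b$ in a dendrite $D$, let $\operatorname{Sh}(a,b)$ be the component of $D\setminus\{a,b\}$ that contains $[a,b]\setminus\{a,b\}$.

**Theorem 2.1.** *Let $D$ be a nondegenerate dendrite, $p:D\to X$ a continuous map to a metric space, and $m$ a Borel probability measure on $D$. Suppose that, for some $\kappa,s>0$,*
$$m(\operatorname{Sh}(a,b))\ge\kappa\,d(p(a),p(b))^s\qquad\text{for all }a\ne b.$$
*Then there is a $(1/s)$-Hölder map $\gamma:[0,1]\to p(D)$, with constant $C_s\kappa^{-1/s}$, such that $\gamma_*\mathcal L=p_*m$.*

*If moreover every arc of $D$ is $m$-null and $p$ is injective on a Borel set of full measure, then $\gamma$ can be chosen injective on a Borel set of full measure.*

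The following lemma is the six-colour case of a theorem of Asinowski et al. [As]. We include their argument because we need it for countable sets.

**Lemma 2.2.** *Let $x_1,x_2,\dots$ enumerate a finite or countable linearly ordered set. It can be coloured with six colours so that, for every $n$, any $16$ elements that are consecutive in the ordered set $\{x_1,\dots,x_n\}$ include all six colours.*

*Proof.* Insert the elements one at a time, initially uncoloured. We maintain two properties:

* every run of consecutive elements that misses some colour has length at most $15$;
* between two elements of the same colour lie at least five elements.

After an insertion, there may be a maximal run of $16$ elements missing colour $i$. Its middle six elements carry each of the other five colours at most once, so one of them is uncoloured. Give it colour $i$. This preserves the second property, and doing it for each $i$ in turn restores the first.

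Colours are never changed. At the end, colour the remaining elements arbitrarily. ∎

### Proof of Theorem 2.1

Rescale the metric so that $\kappa=1$.

**Step 1. Branches and spines.** A *branch* $v$ consists of a nondegenerate subcontinuum $D_v$ and a root $o_v\in D_v$. The branch $v_0$, of generation $0$, is $D$ with any root.

Given $v$, choose $e_v\in D_v\setminus\{o_v\}$ with
$$R_v:=d(p(o_v),p(e_v))=\max_{x\in D_v}d(p(o_v),p(x)).$$
The *spine* of $v$ is $S_v=[o_v,e_v]$. Fix a homeomorphism $\sigma_v:[0,1]\to S_v$ with $\sigma_v(0)=o_v$, and put $f_v=p\circ\sigma_v$. We call the points in the domain of $f_v$ *positions*.

The *children* $u$ of $v$ correspond to the components $U_u$ of $D_v\setminus S_v$. We set $D_u=\overline{U_u}=U_u\cup\{o_u\}$, where $o_u=\sigma_v(t_u)$, and $m_u=m(U_u)$. The sets $U_u$ of one generation are pairwise disjoint, and $R_u\le2R_v$.

Let $0\le a<b\le1$. An arc from a point of $\sigma_v((a,b))$ to a point outside $\sigma_v((a,b))\cup\bigcup_{a<t_u<b}U_u$ passes through $\sigma_v(a)$ or $\sigma_v(b)$. Here we use that an arc can leave $D_v$ only through $o_v$. The hypothesis therefore gives
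$$m\big(\sigma_v((a,b))\big)+\sum_{a<t_u<b}m_u\ \ge\ d(f_v(a),f_v(b))^s.\tag{1}$$
Such sums always run over children of $v$. For $v\ne v_0$, the left side is at most $m_v$.

If $v\neq v_0$ has a child $u$, apply (1) on one of the intervals $(0,t_u)$ and $(t_u,1)$. This gives $m_v-m_u\ge(R_v/2)^s$. Hence, along every infinite chain $v_0,v_1,\dots$ of successive children,
$$\operatorname{diam}p(D_{v_n})\le 2R_{v_n}\to0.\tag{2}$$

**Step 2. Colouring the children.** Order the children of $v$ that have positive mass by position, breaking ties arbitrarily. Enumerate them by nonincreasing mass and colour them by Lemma 2.2. Colour the other children arbitrarily. Write $\chi(u)\in\{1,\dots,6\}$ for the colour of $u$.

We claim that, for every colour $i$ and all $0\le a<b\le1$,
$$\tfrac16\,m\big(\sigma_v((a,b))\big)+\sum_{a<t_u<b,\ \chi(u)=i}m_u\ \ge\ 16^{-s-1}\,d(f_v(a),f_v(b))^s.\tag{3}$$

List the children of positive mass with $a<t_u<b$ in the order of enumeration. Let $M_1\ge M_2\ge\cdots$ be their masses, padded with zeros if the list is finite. When the $16j$-th of them is inserted, the first $16j$ of them are consecutive, so at least $j$ of these have colour $i$. Thus the sum in (3) is at least
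$$\sum_{j\ge1}M_{16j}\ge\frac1{16}\sum_{l\ge16}M_l.$$

The positions of the first $15$ children on the list cut $(a,b)$ into at most $16$ open intervals. By the triangle inequality and (1), applied to one of these intervals,
$$m\big(\sigma_v((a,b))\big)+\sum_{l\ge16}M_l\ge16^{-s}d(f_v(a),f_v(b))^s.$$
This proves (3).

**Step 3. Loops.** For a child $u$ of $v$, put
$$\rho_u=\tfrac14\operatorname{diam}f_v([0,t_u]).$$
Call $u$ *small* if $R_u\le\rho_u$, and *large* otherwise.

Every branch $v$ has a *main loop*. It consists of four passes, numbered $1,2,3,4$, which run along all of $f_v$ forwards, backwards, forwards and backwards.

Some large branches $u$ with $\rho_u>0$ will also have a *short loop*. It consists of two passes, numbered $5,6$, which run forwards and backwards along $f_u|_{[0,\tau_u]}$. Here $\tau_u$ is the first position with $d(f_u(0),f_u(\tau_u))=\rho_u$. The branch $v_0$ has no short loop.

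Say that pass $i$ of $v$ *covers* a position if that pass exists and visits the position. We decide which branches have short loops, and insert the loops into one another, generation by generation. Let $u$ be a child of $v$ with colour $i$. All insertions are made at position $t_u$.

* If $u$ is small and pass $i$ of $v$ covers $t_u$, insert the main loop of $u$ in pass $i$. In every other case, insert it in pass $2$ of $v$.
* If $u$ is large, $\rho_u>0$, and pass $i$ of $v$ covers $t_u$, give $u$ a short loop and insert that loop in pass $i$. In every other case, $u$ has no short loop.

**Step 4. Assembling the loops.** Regard each loop $\ell$ as a closed path $h_\ell$ in $X$, defined on $[0,4]$ or $[0,2]$, with one unit interval for each pass. We assign it a nondegenerate closed interval $J_\ell$, starting with $[0,1]$ for the main loop of $v_0$.

Given $J_\ell$, choose a continuous nondecreasing map $\beta_\ell$ from $J_\ell$ onto the domain of $h_\ell$. We require the fibre over each of the countably many insertion parameters to be nondegenerate. For the loops $\ell'$ inserted in $\ell$, choose pairwise disjoint intervals $J_{\ell'}$ in the interiors of the corresponding fibres, with $|J_{\ell'}|\le|J_\ell|/2$.

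Put $g_\ell=h_\ell\circ\beta_\ell$. Write $J_v$ for the interval of the main loop of $v$.

Let $g_n(t)=g_\ell(t)$, where $\ell$ is the deepest loop of generation at most $n$ with $t\in J_\ell$. By (2), $g_n$ converges pointwise to a Borel map $g:[0,1]\to p(D)$.

If $\ell$ is a loop of $v$, then $g(J_\ell)\subset p(D_v)$, and for $t\in J_\ell$,
$$d(g(t),p(o_v))\le\begin{cases}R_v&\text{if $\ell$ is the main loop},\\ 2\rho_v&\text{if $\ell$ is the short loop}.\end{cases}\tag{4}$$
The first bound is clear. We prove the second for $g_n$, by downward induction on the generation of $\ell$, and then let $n\to\infty$. The path $h_\ell$ stays within $\rho_v$ of $p(o_v)$. A loop inserted in $\ell$ belongs to a child $u$ with $t_u\le\tau_v$, so $\rho_u\le\rho_v/2$. It is either a short loop or the main loop of a small child. In both cases $g_n$ stays within $2\rho_u\le\rho_v$ of $p(o_u)$ on its interval. This proves (4).

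Next, if $t\in J_\ell=[\alpha,\alpha']$, then
$$d(g(t),g_\ell(t))\le2\min\big\{\operatorname{diam}g_\ell([\alpha,t]),\ \operatorname{diam}g_\ell([t,\alpha'])\big\}.\tag{5}$$
Indeed, the left side vanishes unless $t\in J_{\ell'}$ for a loop $\ell'$ inserted in $\ell$. Suppose that $\ell'$ belongs to the child $u$ of $v$, so that $g_\ell(t)=p(o_u)$.

* If $\ell'$ is short or $u$ is small, the left side is at most $2\rho_u$. Both sets on the right contain $f_v([0,t_u])$, which has diameter $4\rho_u$.
* Otherwise $\ell'$ is inserted in pass $2$. The left side is at most $R_u\le2R_v$, and both sets on the right contain $f_v([0,1])$.

**Step 5. Lifting the measure.** We define a map $\theta:D\times\{1,\dots,6\}\to[0,1]$ with $g(\theta(x,i))=p(x)$.

Suppose first that $x$ lies on a spine. Write $x=\sigma_v(t)$ with $v$ of least generation. Use pass $i$ of $v$ if it covers $t$, and pass $2$ otherwise. Let $\ell$ be the loop containing that pass. Define $\theta(x,i)$ to be the left endpoint of the fibre of $\beta_\ell$ over the parameter at which the pass visits $t$. This point lies in no interval inserted in $J_\ell$, so $g(\theta(x,i))=p(x)$.

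Otherwise $x\in U_{v_n}$ for all $n\ge1$, along a unique infinite chain. Let $\theta(x,i)$ be the limit of the left endpoints of the intervals $J_{v_n}$. To see that the limit exists, note two facts.

* If $v_n$ has no short loop, then $J_{v_n}$ contains the intervals of all loops of all its descendants.
* If $v_n$ has a short loop, then it is large, so $J_{v_n}\subset J_{v_{n-1}}$.

Either the first case occurs infinitely often, or the intervals $J_{v_n}$ are eventually nested. Since $|J_{v_n}|\le2^{-n}$, the limit exists and lies in infinitely many $J_{v_n}$. By (2), $g(\theta(x,i))=p(x)$.

The map $\theta$ is Borel. It is piecewise monotone on each spine, and elsewhere it is a pointwise limit of countably valued Borel maps.

Let $\nu$ be the image under $\theta$ of the product of $m$ with the uniform measure on $\{1,\dots,6\}$. Then $g_*\nu=p_*m$. Small branches have no short loop, so
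$$\theta(U_u\times\{1,\dots,6\})\subset J_u\qquad\text{for every small }u.\tag{6}$$

**Step 6. Every part of a pass carries enough mass.** Suppose that pass $i$ of $v$ belongs to the loop $\ell$ and covers positions $a<b$. Let $I(v,i,a,b)$ be the $\beta_\ell$-preimage of the set of parameters at which this pass has position in $(a,b)$. We call this open interval a *piece* belonging to $v$. Its *displacement* is $d(f_v(a),f_v(b))$.

Put $k=\lfloor8^s\rfloor+1$ and $c=16^{-s-1}(2k)^{-s}$. We claim that
$$\nu(I)\ge c\Delta^s\qquad\text{for every piece $I$ of displacement at least }\Delta>0.\tag{7}$$

We first prove a dichotomy. *Either $\nu(I)\ge c\Delta^s$, or $I$ contains $k$ disjoint pieces of displacement at least $\Delta/8$ that belong to distinct children of $v$.*

Let $I=I(v,i,a,b)$. Choose $a'\in(a,b)$ with $d(f_v(a),f_v(a'))=\Delta/2$. Then $d(f_v(a'),f_v(b))\ge\Delta/2$, and $\rho_u\ge\Delta/8$ for every child with $t_u>a'$.

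Suppose that at least $k$ large children $u$ of colour $i$ have $t_u\in(a',b)$. Each has a short loop whose interval lies in $I$. The pieces $I(u,5,0,\tau_u)$ have displacement $\rho_u$, so the second alternative holds.

Otherwise the positions of these large children cut $(a',b)$ into at most $k$ open intervals. One of them, $(a'',b'')$, satisfies $d(f_v(a''),f_v(b''))\ge\Delta/(2k)$. Every child $u$ of colour $i$ with $t_u\in(a'',b'')$ is small, so $J_u\subset I$. Also $\theta$ maps $\sigma_v((a'',b''))\times\{i\}$ into $I$. By (6) and (3), $\nu(I)\ge c\Delta^s$. This proves the dichotomy.

Now iterate the dichotomy with $\Delta,\Delta/8,\Delta/8^2,\dots$, stopping at a piece when the first alternative holds. Let $N_j$ be the number of pieces stopped at depth $j$, and let $N'_n$ be the number that reach depth $n\geq1$. Then
$$\sum_{j<n}N_jk^{-j}+N_n'k^{-n}=1.$$
The stopped pieces are disjoint. Each one at depth $j$ has mass at least $c(8^{-j}\Delta)^s\ge ck^{-j}\Delta^s$. Hence
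$$\nu(I)\ge c\Delta^s(1-N'_nk^{-n}).$$

The pieces at depth $n$ belong to distinct branches $u$ of one generation. By (1), each of these has $m_u\ge(8^{-n}\Delta)^s$. Thus $N'_n\le8^{ns}\Delta^{-s}$. Since $k>8^s$, letting $n\to\infty$ proves (7).

**Step 7. The Hölder estimate.** For $t\le t'$, put $\Phi(t,t')=\big(\nu((t,t'))/c\big)^{1/s}$. A loop has at most four passes, so (7) gives
$$\operatorname{diam}g_\ell([t,t'])\le4\Phi(t,t')\qquad\text{whenever }[t,t']\subset J_\ell.\tag{8}$$
Let $\ell$ be a loop of $v$ with $J_\ell=[\alpha,\alpha']$. Since $g_\ell(\alpha)=g_\ell(\alpha')=p(o_v)$, inequalities (5) and (8) give
$$d(g(t),p(o_v))\le12\min\{\Phi(\alpha,t),\Phi(t,\alpha')\}\qquad(t\in J_\ell).\tag{9}$$

Now take any $t<t'$ in $[0,1]$, and let $\ell$ be the deepest loop whose interval contains both. If $t\in J_{\ell'}$ for some $\ell'$ inserted in $\ell$, then $t'$ lies to the right of $J_{\ell'}$. Applying (9) to $\ell'$ gives $d(g(t),g_\ell(t))\le12\Phi(t,t')$. If there is no such $\ell'$, then $g(t)=g_\ell(t)$. The same reasoning applies to $t'$. With (8), we obtain
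$$d(g(t),g(t'))\le28\,\Phi(t,t').$$

Let $Q(y)=\min\{t\in[0,1]:\nu([0,t])\ge y\}$. Then $Q_*\mathcal L=\nu$, and $\nu((Q(y),Q(y')))\le y'-y$ for $y<y'$. Therefore $\gamma=g\circ Q$ is $(1/s)$-Hölder with constant $28c^{-1/s}$, and $\gamma_*\mathcal L=p_*m$.

**Step 8. Injectivity.** Assume the additional hypotheses. There are only countably many spines, so $p$ is injective on a Borel set $D'$ of full measure that misses all of them. On $D'$, the value $\theta(x,i)=\theta(x)$ does not depend on $i$.

Since $g\circ\theta=p$, the map $\theta$ is injective on $D'$ and $g$ is injective on $\theta(D')$. The set $\theta(D')$ is Borel by the Lusin–Souslin theorem, and it has full $\nu$-measure.

Since arcs are null, $m$ has no atoms. Hence $\nu$ has no atoms, and $Q$ is injective. So $\gamma$ is injective on the Borel set $Q^{-1}(\theta(D'))$, which has full measure. ∎

## 3. Cell systems

A *cell system* on a nondegenerate continuum $X$ consists of a rooted tree with finite levels $W_0=\{\varnothing\},W_1,W_2,\dots$, and a continuum $K_w\subset X$ for each vertex $w$. We require
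$$K_\varnothing=X,\qquad K_w=\bigcup_{w'\text{ child of }w}K_{w'},\qquad\max_{w\in W_n}\operatorname{diam}K_w\to0.$$

Let $\Omega$ be the space of infinite rays from the root, and let $[w]$ be the set of rays through $w$. Let $\pi:\Omega\to X$ be the coding map, which is a continuous surjection. Let $G_w$ be the graph on the children of $w$ in which two children are adjacent when their cells meet. It is connected because $K_w$ is connected.

**Proposition 3.1.** *Let $P$ be a Borel probability measure on $\Omega$ such that, for some $\kappa>0$,*
$$P[w']\ge\kappa(\operatorname{diam}K_w)^s\quad\text{whenever $w'$ is a child of }w.\tag{10}$$
*Then there is a $(1/s)$-Hölder surjection $\gamma:[0,1]\to X$, with constant $2C_s\kappa^{-1/s}$, such that $\gamma_*\mathcal L=\pi_*P$. It can be chosen injective on a Borel set of full measure if, in addition:*

* (i) *$\pi$ is injective on a Borel set of full measure;*
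* (ii) *there is $\eta>0$ with $P[w']\ge\eta P[w]$ whenever $w'$ is a child of $w$;*
* (iii) *every $G_w$ has a vertex of degree at least $3$.*

*Proof.* **The dendrite.** Choose a spanning tree $T_w$ of each $G_w$. Under (iii), choose it with a vertex of degree at least $3$, so that it has at least three leaves. For each edge $e=\{w',w''\}$ of $T_w$, choose a point $x_e\in K_{w'}\cap K_{w''}$. Also choose two rays coding $x_e$, one in $[w']$ and one in $[w'']$.

Let $Y_n$ be the finite topological graph with vertex set $W_n$ and one edge for each edge $e$ of each $T_w$ with $w$ of level less than $n$. This edge joins the level-$n$ vertices of the two rays chosen for $e$.

The graph $Y_{n+1}$ arises from $Y_n$ by replacing each vertex $w$ with the tree $T_w$. So every $Y_n$ is a tree. Collapsing the trees $T_w$, $w\in W_n$, defines a monotone surjection $Y_{n+1}\to Y_n$. The inverse limit $D$ is therefore a dendrite. It consists of $\Omega$ and, for each $e$, an arc joining the two chosen rays.

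For $w\in W_n$, let $D(w)\subset D$ be the preimage of the vertex $w$ of $Y_n$. It is an inverse limit of trees, hence a continuum, and $D(w)\cap\Omega=[w]$.

Define $p=\pi$ on $\Omega$ and $p=x_e$ on the arc $e$. The preimage of the open star of $w$ in $Y_n$ is an open set that contains $D(w)$ and is mapped into $K_w$. Hence $p$ is continuous at the points of $\Omega$. Elsewhere it is locally constant. Let $m=P$, regarded as a measure on $D$.

**The mass condition.** Suppose that $\Delta=d(p(a),p(b))>0$. Choose $z\in[a,b]$ with $d(p(z),p(a))=\Delta/2$. Then $d(p(z),p(b))\ge\Delta/2$. If $z\in\Omega$, put $\omega=z$. Otherwise let $\omega$ be an endpoint of the arc $e$ containing $z$.

Let $w$ be the first vertex on $\omega$ with $\operatorname{diam}K_w<\Delta/2$. It is not the root, so (10) gives
$$P[w]\ge\kappa(\Delta/2)^s.\tag{11}$$
The set $D(w)$, together with $e$ if $z\notin\Omega$, is connected and contains $z$. Its image lies in $K_w$, which contains neither $p(a)$ nor $p(b)$. Thus $D(w)\subset\operatorname{Sh}(a,b)$, and Theorem 2.1 applies with constant $2^{-s}\kappa$.

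Stopping in the same way along any ray shows that $\pi_*P$ has full support. The image of $\gamma$ is compact and has full measure, so it is $X$.

**Arcs are null under (ii) and (iii).** Let $A\subset D$ be an arc, and let $w_1,w_2,w_3$ be distinct leaves of some $T_w$. Suppose that $A$ contains points $z_i\in D(w_i)$ for $i=1,2,3$. After relabelling, $z_2\in[z_1,z_3]$.

The sets $D(w')$, for the children $w'\ne w_2$ of $w$, together with the arcs of the tree $T_w-w_2$, form a connected set. It contains $z_1$ and $z_3$ but not $z_2$, which is impossible.

So for every $w$, the arc $A$ misses $[w']$ for some child $w'$ of $w$. By (ii), $m(A)\le(1-\eta)^n$ for all $n$. Together with (i), this verifies the additional hypotheses of Theorem 2.1. ∎

## 4. Iterated function systems

### Proof of Theorem A

Connectedness is clearly necessary. Assume that all the $E_j$ are connected.

For a path $w$ in the graph, write $r_w$ for its contraction ratio and $t(w)$ for its terminal vertex. Let $E_w$ be the corresponding similar copy of $E_{t(w)}$. By the theorem of Mauldin and Williams [MW] (see also [RZ1, §8]):

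* $0<\mathcal H^s(E_i)<\infty$ for all $i$;
* $\mathcal H^s(E_w\cap E_{w'})=0$ for distinct paths $w,w'$ of equal length from the same vertex.

In particular, each $E_i$ is nondegenerate.

Fix $j$, and let $\mu$ be the normalized measure $\mathcal H^s|_{E_j}$. For any $q\ge1$, the paths from $j$ whose lengths are multiples of $q$ define a cell system on $E_j$. Almost every point has a unique coding. Let $P$ be the image of $\mu$ under the inverse of the coding map. Then $\pi_*P=\mu$, condition (i) holds, and
$$P[w]=r_w^s\,\mathcal H^s(E_{t(w)})/\mathcal H^s(E_j).$$
This formula gives (10) and (ii), with constants depending on $q$. By Proposition 3.1, every $E_i$ is a continuous image of $[0,1]$, hence locally connected.

*Case 1: some $E_i$ is an arc.* By strong connectivity, $E_j$ is similar to a nondegenerate subcontinuum of $E_i$, so it is an arc. The measure $\mu$ is nonatomic and has full support. Hence there is a homeomorphism $\gamma:[0,1]\to E_j$ with $\gamma_*\mathcal L=\mu$.

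Let $t<t'$ and $\Delta=|\gamma(t)-\gamma(t')|$. As in (11), some cell of measure at least $\kappa(\Delta/2)^s$ meets $\gamma((t,t'))$ and misses $\gamma(t)$ and $\gamma(t')$. Being connected, it lies in $\gamma((t,t'))$. Thus $t'-t\ge\kappa(\Delta/2)^s$, and $\gamma$ is $(1/s)$-Hölder.

*Case 2: no $E_i$ is an arc.* Then no $E_i$ is a simple closed curve either, since its small cells would be arcs. A nondegenerate locally connected continuum that is neither an arc nor a simple closed curve contains a simple triod, that is, a copy of the letter Y [Na, 8.40].

Fix such a triod $Y\subset E_i$, and cut each leg into an inner and an outer subarc. Let $Z_0$ be the union of the three inner subarcs. Let $Z_1,Z_2,Z_3$ be the outer subarcs, which are disjoint compact sets.

Consider the cells $E_w$, where $w$ is a path of length $q$ from $i$. Let $G$ be the intersection graph of those that meet $Y$, and let $G^0$ be the subgraph of those that meet $Z_0$. Both graphs are connected. For all large $q$:

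* cells meeting different sets among $Z_1,Z_2,Z_3$ are disjoint;
* a cell containing a tip of $Y$ misses $Z_0$.

So $G-G^0$ has at least three components. Deleting a connected subgraph from a path or a cycle leaves at most two components. Therefore $G$ has a vertex of degree at least $3$.

Choose $q$ large enough for all $i$. Then (iii) holds, and the full conclusion of Proposition 3.1 applies.

*Conclusion.* In both cases we have a $(1/s)$-Hölder surjection $\gamma$ with $\gamma_*\mathcal L=\mu$ that is injective on a Borel set $I'$ of full measure. Let $F\subset[0,1]$ be Borel. Then $\gamma(F\cap I')$ is Borel, and its preimage differs from $F$ by a null set. So $\mu(\gamma(F\cap I'))=\mathcal L(F)$.

A $(1/s)$-Hölder map takes $\mathcal L$-null sets to $\mathcal H^s$-null sets, so $\mu(\gamma(F\setminus I'))=0$. Thus $\mu(\gamma(F))=\mathcal L(F)$ and $\mu(\gamma(I'))=1$. Hence $\gamma$ is optimal. ∎

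**Example 4.1.** Let $E_2$ be a segment, generated by its two halves. Let $E_1$ be the union of three half-size copies of $E_2$ meeting at a common endpoint at angles of $120^\circ$. This planar GIFS satisfies the OSC, with open sets made of thin rhombi. It has $s=1$, and both invariant sets are connected and have positive finite length.

A continuous surjection from $[0,1]$ onto $E_1$ visits one tip between visits to the other two. So it passes at least twice through every interior point of that leg. Under an optimal parametrization, properties 1 and 2 force almost every point to have exactly one preimage. Hence $E_1$ has no optimal parametrization.

### Proof of Theorem B

Use the cells $K_w=\varphi_w(K)$ and the Bernoulli measure $P$ with weights $L_i^s$. Then $\pi_*P=\mu$. If $L_w$ is the product of the $L_i$ along the word $w$, then
$$P[wi]=L_w^sL_i^s\ge\Big(\frac{\min_jL_j}{\operatorname{diam}K}\Big)^s(\operatorname{diam}K_w)^s.$$
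Proposition 3.1 gives the first assertion.

Now assume the additional hypotheses. If two distinct sequences code the same point, cancel their common prefix using injectivity. The shifted sequences then code a point of some $\varphi_iK\cap\varphi_jK$ with $i\neq j$. Since $P$ is shift invariant, (i) follows, and so $\mu$ is nonatomic.

For every $q$, the words whose lengths are multiples of $q$ give a cell system satisfying (10) and (ii). Each $\varphi_w$ is a homeomorphism of $K$ onto $K_w$. So Cases 1 and 2 above apply unchanged. ∎

## 5. Proof of Theorem C

**(a) ⇒ (b).** Let $\gamma$ be a $(1/s)$-Hölder surjection with constant $H$. Let $x=\gamma(t)$ and $r\le\operatorname{diam}X\le H$. The interval $\{t'\in[0,1]:|t'-t|\le(r/H)^s\}$ has length at least $(r/H)^s$, and its image lies in $C(x,r)$. So $\gamma_*\mathcal L$ satisfies (b) with $c=H^{-s}$.

**(b) ⇒ (c).** Summing over a disjoint family gives $\Pi_s(X)\le1/c$. In particular, $\Pi_s(X)\le H^s$ for every parametrization with constant $H$.

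For the rest of the proof, assume (c) and normalize $\operatorname{diam}X=1$. We use the Mazurkiewicz metric
$$d^*(x,y)=\inf\{\operatorname{diam}E:\ E\subset X\text{ is a continuum containing }x\text{ and }y\}.$$
The ball $O(x,r)=\{y:d^*(x,y)<r\}$ is a union of continua containing $x$, so it is connected. For $r'>2r$ we have $O(x,r)\subset C(x,r)\subset O(x,r')$.

Let $r\le1$, and let $Z$ be $r$-separated for $d^*$. The sets $C(z,r/5)$, $z\in Z$, are disjoint, so $Z$ is finite by (c). If $Z$ is maximal, the finitely many continua $C(z,r)$ cover $X$. Those that contain a given point $x$ cover a neighbourhood of $x$, on which $d^*(x,\cdot)\le2r$. Hence $d^*$ induces the original topology, and the sets $O(x,r)$ are open.

By doubling, there is an integer $\Lambda$, depending only on the doubling constant, with the following property. Every set that is $r$-separated for $d$ splits into $\Lambda$ classes, in each of which distinct points are more than $10r$ apart. Put
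$$A=12\Lambda+2,\qquad r_n=(3A)^{-n}.$$
For $n\ge1$, let $W_n$ be a maximal $r_n$-separated set for $d^*$. We regard the $W_n$ as disjoint index sets and put $W_0=\{\varnothing\}$.

**Lemma 5.1.** *There is a cell system with levels $W_n$ such that, for $n\ge1$ and $w\in W_n$,*
$$\operatorname{diam}K_w\le Ar_n,\qquad O(w,r_n/3)\cap K_{w'}=\emptyset\quad\text{for all }w'\in W_n\setminus\{w\}.\tag{12}$$

*Proof.* Fix a depth $N$, and cover $X$ by the cells $K_w=C(w,r_N)$, $w\in W_N$. We build the levels $n=N-1,\dots,1$ in turn, so that they satisfy (12).

Write $r=r_n$, and call the cells of level $n+1$ *tiles*. They cover $X$ and have diameter at most $Ar_{n+1}=r/3$. We assign each tile to a parent $w\in W_n$ and let $K_w$ be the union of the tiles assigned to $w$.

Since $W_n$ is $r$-separated for $d^*$, a tile meets at most one of the sets $O(w,r/3)$. If it meets one, assign it to that $w$. This ensures the second part of (12). At this stage, the union of the tiles assigned to $w$ is connected and lies in $B(w,r)$.

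Take a maximal $r$-separated set for $d$, and split it into classes $Y_1,\dots,Y_\Lambda$ as above. For a point $y$ of this set, let $\mathcal F_y$ be the family of tiles meeting $B(y,2r)$. These tiles lie in $B(y,3r)$.

Perform rounds $j=1,\dots,\Lambda$. In round $j$, do the following for each $y\in Y_j$: as long as an unassigned tile of $\mathcal F_y$ meets an assigned tile of $\mathcal F_y$, give the first tile the parent of the second. The unions remain connected.

The families $\mathcal F_y$, $y\in Y_j$, are disjoint. So a tile assigned to $w$ in round $j$ lies in a ball $B(y,3r)$ that contains a tile assigned to $w$ before that round. Each round therefore increases the radius of the union about $w$ by at most $6r$. At the end, its diameter is at most $2(6\Lambda+1)r=Ar$.

Every tile gets assigned. To see this, take a point $x$ in it, and a point $y\in\bigcup_j Y_j$ with $d(x,y)<r$. Take also a continuum $E$ of diameter less than $r$ that joins $x$ to some $w\in W_n$. The tiles meeting $E$ belong to $\mathcal F_y$ and have a connected intersection graph. One of them contains $w$ and was assigned at the start. So all of them are assigned once $y$ has been treated.

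Finally, make all cells of level $1$ children of the root.

Now let $N\to\infty$. Along a diagonal subsequence, each parent map $W_{n+1}\to W_n$ is eventually constant, and each $K_w$ converges in the Hausdorff metric. Hausdorff limits preserve connectedness, finite unions, diameter bounds and disjointness from a fixed open set. The limit is the required cell system. ∎

For $w\in W_n$ with $n\ge1$, put $C_w=C(w,r_n/7)\subset O(w,r_n/3)$. By (12),
$$\pi^{-1}(C_w)\subset[w].\tag{13}$$
In particular, the sets $C_w$ are pairwise disjoint when $w$ ranges over an antichain of the tree. Note also that the parent of $w$ has a cell of diameter at most $Ar_{n-1}=3A^2r_n$.

**(c) ⇒ (a).** Write $|u|$ for the level of $u$. Let $V(w)$ be the supremum of $\sum_ur_{|u|}^s$ over finite antichains in the subtree rooted at $w$. Then
$$V(w)\ge r_{|w|}^s,\qquad V(w)\ge\sum_{w'\text{ child of }w}V(w'),\qquad V(\varnothing)\le7^s\Pi_s(X).$$
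The last inequality follows from the disjointness of the sets $C_w$, and from $\Pi_s(X)\ge1$ for the antichain $\{\varnothing\}$.

Define a probability measure $P$ on $\Omega$ by dividing the mass of each vertex among its children in proportion to $V$. By induction,
$$P[w]\ge\frac{V(w)}{V(\varnothing)}\ge\frac{r_{|w|}^s}{7^s\Pi_s(X)}.$$
Thus (10) holds with $\kappa=(21A^2)^{-s}/\Pi_s(X)$. Proposition 3.1 gives (a), with Hölder constant at most $42A^2C_s\,\Pi_s(X)^{1/s}$.

**Prescribing the measure.** Let $\mu$ satisfy (b). Choose $P$ with $\pi_*P=\mu$, for instance the image of $\mu$ under the Borel map that selects the lexicographically least coding. By (13),
$$P[w]\ge\mu(C_w)\ge c\,(r_{|w|}/7)^s.$$
So (10) holds, and Proposition 3.1 gives a $(1/s)$-Hölder surjection with $\gamma_*\mathcal L=\mu$. The converse was shown in the proof of (a) ⇒ (b). ∎

A metric space has *bounded turning* if $d^*\le Cd$ for some constant $C$. In that case $C(x,r)$ contains a ball about $x$ of radius comparable to $r$. Ahlfors regular spaces are doubling, so Theorem C gives the following result, which involves no self-similarity.

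**Corollary 5.2.** *Every nondegenerate Ahlfors $s$-regular continuum of bounded turning has a $(1/s)$-Hölder parametrization that carries $\mathcal L$ to the normalized measure $\mathcal H^s$.*
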